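\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\room}{\operatorname{room}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cnt}{\operatorname{cnt}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\qp}{\operatorname{qp}}

\title{Distributed $(2\Delta-2)$-Edge Coloring in $\cO(\log_\Delta n+\log^*n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coloring the edges of a graph with $2\Delta-2$ colors, one fewer than the greedy algorithm needs, takes $\Omega(\log_\Delta n)$ deterministic and $\Omega(\log_\Delta\log n)$ randomized rounds in the \LOCAL{} model [Chang, He, Li, Pettie \& Uitto, SODA'18]. Jakob, Maus and Schager reduced the problem to $(2\Delta-1)$-edge coloring with an overhead of $\cO(\log n)$ rounds.

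We match both lower bounds for every $\Delta\ge3$, up to an additive $\cO(\log^*n)$. Our deterministic algorithm takes $\cO(\log_\Delta n+\log^*n)$ rounds in total, which is optimal for all $\Delta\le n^{1/\log^*n}$. Our randomized algorithm takes $\cO(\log_\Delta\log n+\log^*n)$ rounds. For large $\Delta$, both use at most $2\Delta-\Delta^{1-\varepsilon}$ colors. For $\Delta=n^{\Omega(1)}$, the deterministic algorithm finds a $(2-\Omega(1))\Delta$-edge coloring in $\cO(\log^*n)$ rounds.

The main new tool is an orientation algorithm. On a $d$-regular graph with $k=\log_dn$ and $d\ge\mathrm{poly}(k)$, it gives every vertex $\Omega(d/k^2)$ outgoing edges in $\cO(k)$ rounds.
\end{abstract}

\section{Introduction}

With $2\Delta-1$ colors, every partial edge coloring of a graph of maximum degree $\Delta$ can be completed. With one color fewer this fails, and the distributed complexity changes. Chang, He, Li, Pettie and Uitto \cite{CHLPU} showed that $(2\Delta-2)$-edge coloring requires $\Omega(\log_\Delta n)$ deterministic rounds and $\Omega(\log_\Delta\log n)$ randomized rounds, even on trees.

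We work in the \LOCAL{} model \cite{Linial}. The $n$ vertices of a simple graph have distinct $\cO(\log n)$-bit identifiers, know $n$ and $\Delta$, and communicate in synchronous rounds. Message size and local computation are unrestricted.

The lower bounds decrease as $\Delta$ grows, while the general upper bounds do not. The main theorem of Jakob, Maus and Schager \cite{JMS} solves the problem in $\cO(\log n)+T_{2\Delta-1}(n,\Delta-1)$ rounds, where the second term is the complexity of $(2\Delta-1)$-edge coloring. No improvement of the greedy subroutine makes this sublogarithmic. They also give a reduction with overhead $\cO(\log_\Delta n)$, but it calls a maximal independent set (MIS) algorithm on a graph of degree $\mathrm{poly}(\Delta)$. With known MIS algorithms, it is optimal only while $\Delta$ is at most a small power of $\log n$.

\subsection{Our contributions}

We lower the overhead to $\cO(\log_\Delta n)$ and replace the greedy term by $\cO(\log^*n)$.

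\begin{theorem}\label{thm:det}
For every $\Delta\ge3$, a $(2\Delta-2)$-edge coloring of an $n$-vertex graph of maximum degree $\Delta$ can be computed in $\cO(\log_\Delta n+\log^*n)$ deterministic \LOCAL{} rounds.
\end{theorem}

Thus the deterministic complexity is $\Theta(\log_\Delta n)$ throughout the range $3\le\Delta\le n^{1/\log^*n}$. Above this range it is $\cO(\log^*n)$. The randomized statement is analogous.

\begin{theorem}\label{thm:rand}
For every $\Delta\ge3$, such a coloring can be computed with high probability in $\cO(\log_\Delta\log n+\log^*n)$ randomized \LOCAL{} rounds.
\end{theorem}

Both algorithms save many colors when the degree is large.

\begin{theorem}\label{thm:fewer}
There is a constant $C$ such that the following holds for every fixed $\varepsilon>0$ and all $\Delta\ge\Delta_0(\varepsilon)$. Let $k=\max\{2,\log_\Delta n\}$. An edge coloring with at most
\[
2\Delta-\max\{\Delta^{1-\varepsilon},\ \Delta/k^{C}\}
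\]
colors can be computed in $\cO(k+\log^*n)$ deterministic rounds. For randomized algorithms, the same holds with $k=\max\{2,\log_\Delta\log n\}$.
\end{theorem}

Two questions remain. We do not know whether the additive $\log^*n$ is necessary when it dominates. We also do not know whether $(2-c)\Delta$ colors, for an absolute constant $c>0$, are achievable in the same time for all large $\Delta$.

\subsection{Our technique in a nutshell}

As in \cite{JMS}, vertices first obtain exclusive control over some nearby edges. They use these edges to create slack, and the edges that have slack are colored last. We create enough slack that an approximate greedy algorithm can finish the job.

Sinkless orientation gives every vertex a $\Delta^{-\gamma}$ fraction of its edges in $\cO(k/\gamma)$ rounds, where $k=\log_\Delta n$. When $\Delta$ is much larger than $k$, this fraction is too small for our purposes. We raise it to $\Omega(1/k^2)$. Each vertex maintains the distribution of a random walk. As long as the distributions of its neighbors overlap little, its entropy grows by $\Omega(\log\Delta)$ per step, so this can last for only $\cO(k)$ steps. Once they overlap, the vertex can push flow along some edges and pull flow along others so that the flows nearly cancel at the ends of the walks. Orienting each edge along the total flow gives every vertex many outgoing edges.

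With these edges, a vertex can use up almost all of a small part of the palette, which we call a cell. It picks a cell from which many of its neighbors also use a constant fraction of the colors. The edges to those neighbors then see many repeated colors, which gives slack $\Delta/\mathrm{poly}(k)$.

Finally, we show that slack $\delta\Delta$ suffices to color all but a subgraph of degree $\cO(\delta\Delta)$ in $\delta^{-o(1)}+\cO(\log^*n)$ rounds, however large $\Delta$ is. For $\delta=1/\mathrm{poly}(k)$, this fits into the time budget. The remaining edges are colored with fewer new colors than we have saved.

\subsection{Related work}

\paragraph{Greedy edge coloring.}
The bounds of \cite{JMS} in Table~\ref{tab} use the algorithms of \cite{BBKO,GG}. Our completion procedure borrows degree halving in batches from \cite{Barenboim,FHK} and color space reduction from \cite{Kuhn20,BKO}. Creating slack through repeated colors is standard in randomized coloring; see \cite{EPS}. Our use of polynomial curves follows \cite{Linial,Kuhn09}. Assigning private neighbors in a lossless expander is a familiar idea from data structures \cite{BMRV}.

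\paragraph{Non-greedy edge coloring.}
With considerably more time, far fewer colors suffice. Known deterministic results include $3\Delta/2$ colors in $\cO(\Delta^2\log n)$ rounds \cite{HSO} and $(3/2+\varepsilon)\Delta$ colors in $\cO_\varepsilon(\log^2\Delta\log n)$ rounds \cite{MNS}. For $\Delta+1$ and $(1+\varepsilon)\Delta$ colors, see \cite{Bernshteyn,BMV,BNN,BBNa}. The reduction of $\Delta$-vertex coloring to MIS in \cite{BBNo} also applies to our problem through the line graph. Randomized $\cO(\log^*n)$-round algorithms were known for $\Delta\ge\log^{1+\Omega(1)}n$ \cite{EPS}.

\paragraph{Orientations.}
Sinkless orientation takes $\cO(\log_\Delta n)$ rounds \cite{GS}, and balanced orientation with discrepancy $\varepsilon\Delta+\cO(1)$ takes $\cO(\varepsilon^{-1}\log n)$ rounds \cite{MNS}. Our alternative between overlap and growth is modeled on the spanner algorithm of Derbel, Gavoille, Peleg and Viennot \cite{DGPV}. We use distributions in place of their vertex sets in order to control congestion.

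\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Source & Deterministic & Randomized\\
\midrule
\cite{CHLPU} & $\Omega(\log_\Delta n)$ & $\Omega(\log_\Delta\log n)$\\
\cite{JMS} & $\cO(\log^{12}\Delta+\log n)$ & $\cO(\log^{12}\Delta+\log\log n)$\\
\cite{JMS} & $\widetilde\cO(\log^{5/3}n)$ & $\widetilde\cO(\log^{5/3}\log n)$\\
\cite{JMS} & $\cO(\log_\Delta n)+T_{\mathrm{MIS}}(\Delta^2n,\mathrm{poly}\,\Delta)$ & \\
This paper & $\cO(\log_\Delta n+\log^*n)$ & $\cO(\log_\Delta\log n+\log^*n)$\\
\bottomrule
\end{tabular}
\caption{Round complexity of $(2\Delta-2)$-edge coloring.}\label{tab}
\end{table}

\subsection{Organization of the paper}

Section~\ref{sec:orient} gives the orientation algorithm and Section~\ref{sec:complete} the completion procedure. Section~\ref{sec:det} combines them, and Section~\ref{sec:rand} treats the randomized case. Appendix~\ref{app} states the results that we use from the literature.

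\section{Preliminaries}

We write $[K]=\{1,\dots,K\}$, take logarithms to base $2$, and use $\qp(x)$ for a bound of the form $(\log x)^{\cO(\log\log x)}$. Several auxiliary objects below are shown to exist by a probabilistic argument. They depend only on global parameters, so all vertices can find the same object by exhaustive search.

We may assume that $G$ is $\Delta$-regular. Take two copies of $G$. For each vertex $v$, add $\Delta-\deg(v)$ copies of $K_{\Delta,\Delta}$ minus an edge, and join the two deficient vertices of each to the two copies of $v$. The vertex $v$ simulates these vertices. The new graph has $\cO(n\Delta^2)$ vertices, which does not affect our bounds.

A \emph{labeling} is an auxiliary proper edge coloring. Let $\Lambda=2^{11}$.

\begin{lemma}[Few labels]\label{lem:labels}
In a graph of maximum degree at most $d$, a labeling with $Rd$ labels can be turned into one with at most $\Lambda d$ labels in $\cO(1+\log^*R)$ rounds. In particular, such a labeling can be computed from the identifiers in $\cO(\log^*n)$ rounds.
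\end{lemma}

\begin{proof}
Suppose $R>\Lambda$, and let $D$ be the least multiple of $3$ with $2^D\ge9R$. Give each label $x$ the set $\Phi(x)=\{(i,f_i(x)):i\in[D]\}$, where the $f_i(x)$ are independent and uniform in $[64d]$.

Fix $s\le d$ labels and reveal their $Ds$ pairs one at a time. Each pair repeats an earlier one with probability at most $s/(64d)$. The probability of at least $Ds/3$ repeats is therefore at most
\[
2^{Ds}\bigl(s/(64d)\bigr)^{Ds/3}\le(2^{-D}s/d)^s .
\]
There are at most $(eRd/s)^s$ sets of $s$ labels, and $\sum_{s\ge1}(eR2^{-D})^s<1$. So we can fix $\Phi$ such that any $s\le d$ labels cover at least $2Ds/3$ pairs.

By Hall's theorem, each vertex can give each incident edge $2D/3$ pairs from the set of its label, with no pair given twice. The two subsets received by an edge intersect, and the edge takes a common pair as its new label. This takes one round and replaces $R$ by $64D\le64(\log R+7)$. Repeating it proves the first claim. For the second, start with pairs of identifiers as labels.
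\end{proof}

\section{How many outgoing edges can we get in $\cO(\log_\Delta n)$ rounds?}\label{sec:orient}

In this section, multigraphs have no loops but may have half-edges, that is, edges with only one endpoint.

\begin{theorem}\label{thm:orient}
There is a constant $c_0$ with the following property. Let $H$ be a $d$-regular multigraph whose components have at most $N$ vertices. Let $k\ge\max\{2,\log_dN\}$, and suppose $d\ge c_0k^{20}$. Then $H$ can be oriented in $\cO(k)$ deterministic rounds so that every vertex has out-degree at least $d/(c_0k^2)$. The runtime does not depend on the range of the identifiers.
\end{theorem}

We consider one component and set
\[
T=\lceil64k\rceil+1,\qquad r=\lfloor d/(100T^2)\rfloor,\qquad b=d^{1/4},\qquad \xi=b\sqrt{2d\ln(4N)}.
\]
Since $\log N\le k\log d$, a sufficiently large $c_0$ ensures that $d\ge2^{16}$ and $2T\xi\le r/120$.

The algorithm retires vertices in levels $i=0,1,\dots$. Let $U_i$ be the set of vertices that have not retired before level $i$. A half-edge counts as an edge to a vertex that retired at the start.

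Let $W_i$ be the transition matrix of the walk that crosses each incident edge of $H[U_i]$ with probability $1/d$ and otherwise stays put. It is symmetric, hence doubly stochastic. Let $\mu_v^0$ be the point mass at $v$, and let
\[
\mu_u^{i+1}=\sum_vW_i(u,v)\,\mu_v^i .
\]
Thus $\mu_v^i$ is the endpoint distribution of a walk from $v$ that uses $W_{i-1},\dots,W_0$ in this order.

An edge $uv$ of $H[U_i]$ carries a \emph{proposal} in each direction. The proposal $p$ from $v$ to $u$ is \emph{tame} if the measure
\[
\nu_p=\min\{\mu_v^i,\ b\,\mu_u^{i+1}\}
\]
has total mass at least $1/2$; the minimum is taken pointwise. Level $i$ has three steps.
\begin{enumerate}
\item Every $v\in U_i$ selects $r$ of its tame proposals, or all of them if it has fewer. An edge is \emph{selected} if it carries a selected proposal. If it carries two, one of them is dropped.
\item Every vertex incident to at least $r$ selected edges is \emph{served} and retires. The selected edges with a served endpoint, and their selected proposals, are \emph{used} at level $i$.
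\item Simultaneously, all remaining vertices with at least $2d/3$ edges to retired vertices are \emph{anchored} and retire.
\end{enumerate}
An edge is used at most once, because one of its endpoints retires when it is used.

\begin{lemma}\label{lem:retire}
$U_T$ is empty.
\end{lemma}

\begin{proof}
Let $u\in U_{i+1}$. More than $d/3$ edges join $u$ to vertices of $U_i$ that were not served. These vertices selected all their tame proposals, and $u$ is incident to fewer than $r$ selected edges. Hence at least $d/4$ proposals to $u$ are not tame.

Consider one of them, coming from $v$, and let $Z=\{z:\mu_v^i(z)>b\mu_u^{i+1}(z)\}$. Then $\mu_v^i(Z)>1/2$ and $\mu_u^{i+1}(Z)\le1/b$. The data processing inequality for the indicator of $Z$ bounds the relative entropy:
\[
\KL(\mu_v^i\,\|\,\mu_u^{i+1})\ge\tfrac12\log b-1\ge\tfrac1{16}\log d .
\]
By the formula for the Shannon entropy of a mixture,
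\[
\Ent(\mu_u^{i+1})=\sum_vW_i(u,v)\bigl(\Ent(\mu_v^i)+\KL(\mu_v^i\,\|\,\mu_u^{i+1})\bigr)\ge\min_{v\in U_i}\Ent(\mu_v^i)+\tfrac1{64}\log d .
\]
A vertex of $U_T$ would thus have entropy greater than $k\log d\ge\log N$, which is impossible.
\end{proof}

A \emph{flow} assigns a direction and a nonnegative value to every edge. Flows are added with signs.

\begin{lemma}\label{lem:flow}
In $\cO(T)$ rounds we can compute a flow with value at most $1.02$ on every edge and at least $0.48$ on every used edge, whose net outflow at each vertex has absolute value at most $2T\xi$.
\end{lemma}

\begin{proof}
At each level $i$, every vertex $u$ chooses signs $\sigma_p\in\{\pm1\}$ for the used proposals $p$ that it receives, such that
\begin{equation}\label{eq:signs}
\Bigl|\sum_p\sigma_p\nu_p(z)\Bigr|\le\xi\,\mu_u^{i+1}(z)\qquad\text{for all }z .
\end{equation}
Such signs exist. The sum has at most $d$ terms, each bounded by $b\mu_u^{i+1}(z)$. By Hoeffding's inequality, random signs fail at a given $z$ with probability at most $1/(2N)$.

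Let $p$ be used at level $i$ and go from $v$ to $u$. Let $\omega$ be a possible trajectory of the walk defining $\mu_v^i$, ending at $z$. Send
\[
\sigma_p\Pr[\omega]\,\nu_p(z)/\mu_v^i(z)
\]
units from $u$ to $v$ along the edge of $p$, and then along $\omega$. The flow is the sum over all $i$, $p$ and $\omega$.

Fix a level. Summing \eqref{eq:signs} over $z$ shows that the net amount starting at $u$ is at most $\xi$ in absolute value. Summing \eqref{eq:signs} over $u$ shows the same for the net amount ending at $z$, because $\sum_u\mu_u^{i+1}(z)=1$. There are at most $T$ levels, which gives the bound on the net outflow.

Next we bound the flow sent along the trajectories. We have $\nu_p\le\mu_v^i$, and each vertex starts at most $r$ walks per level. As the matrices are doubly stochastic, the expected number of these walks at any vertex is at most $r$ after every step. So one step of one level contributes at most $2r/d$ to an edge, and the total is at most $2T^2r/d\le0.02$. A used edge additionally carries the total mass of $\nu_p$, which lies in $[1/2,1]$.

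Each level takes $\cO(1)$ rounds. The value on an edge depends only on choices made within distance $T+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orient}]
Take the flow of Lemma~\ref{lem:flow}. Add $r/(10d)$ units along every edge from an anchored vertex to a vertex that retired in a strictly earlier step. Now all values are at most $2$, and used edges have value at least $0.4$.

An anchored vertex sends the additional flow on at least $2d/3$ edges and receives it on at most $d/3$ edges. Its net outflow is at least $r/30-2T\xi\ge r/40$.

A served vertex is incident to at least $r$ used edges, so the values on its edges sum to at least $0.4r$. Its net outflow is at least $-r/10-2T\xi\ge-0.11r$. Hence the values on its outgoing edges sum to at least $(0.4-0.11)r/2\ge r/40$.

By Lemma~\ref{lem:retire}, every vertex is served or anchored. Orient every edge along the flow, and arbitrarily if its value is zero. Each vertex has out-degree at least $r/80=\Omega(d/k^2)$.
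\end{proof}

For smaller degrees, sinkless orientation is good enough. We say that a vertex \emph{wins} its outgoing edges.

\begin{corollary}\label{cor:win}
There is a constant $c_1\ge1$ with the following property. Fix $0<\gamma\le1/40$, let $\Delta$ be sufficiently large, and put
\[
k=\max\{2,\log_\Delta n\},\qquad\rho=c_1\min\{k^2,\Delta^\gamma\}.
\]
A $d$-regular multigraph with at most $n$ vertices and $\sqrt\Delta\le d\le\Delta$ can be oriented in $\cO(k/\gamma)$ deterministic rounds so that every vertex wins at least $d/\rho$ edges.
\end{corollary}

\begin{proof}
If $k^2\le\Delta^\gamma$, then $k^{20}\le\Delta^{1/4}$ and $\log_dn\le2k$, so Theorem~\ref{thm:orient} applies with $2k$ in place of $k$. Otherwise, split every vertex into $\lfloor d/\lceil\Delta^\gamma\rceil\rfloor$ vertices of degree at least $\Delta^\gamma$, and apply Theorem~\ref{ext:so}.
\end{proof}

\section{When can we finish a partial coloring quickly?}\label{sec:complete}

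In this section $H$ is a simple graph and the palette is $[K]$. Every vertex $v$ has a set $B_v\subseteq[K]$ of \emph{blocked} colors. Every edge $e$ has a \emph{region} $A_e\subseteq[K]$ from a globally known family $\mathcal A$. Define
\[
\room(e)=|A_e|-|A_e\cap B_u|-|A_e\cap B_v|\qquad\text{for }e=uv .
\]
A color is \emph{free} for $uv$ if it lies outside $B_u\cup B_v$. The room is a lower bound on the number of free colors. Unlike that number, it is determined by only $2|\mathcal A|$ sets per vertex, and this will allow us to estimate it from short samples.

We first treat graphs of small out-degree. Tails offer colors, and heads choose among them.

\begin{lemma}[Offers]\label{lem:offers}
Let $0<\delta\le1/100$ and $|\mathcal A|\le1/\delta$. Suppose $H$ has maximum degree at most $2K$ and is oriented with out-degree at most $\delta^{15}K$. In $\cO(\log^*n)$ rounds, every vertex $u$ can compute pairwise disjoint \emph{offers} $Q_e\subseteq[K]\setminus B_u$ for its outgoing edges, of total size at most $\delta K$, such that the following holds. For every vertex $v$ and every $Y\subseteq[K]$, at most $\delta K$ edges $e=(u\to v)$ satisfy both
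\[
Q_e\subseteq Y\qquad\text{and}\qquad|A_e\setminus B_u|\ge|A_e\cap Y|+\delta K .
\]
\end{lemma}

\begin{proof}
Compute a labeling with $2\Lambda K$ labels. Let $\tau=\delta/5$ and $D=\lceil\delta^{-5}\rceil$. For each label $x$ and each $t\in[K]$, draw a \emph{sample} $S_{x,t}$, a sequence of $Dt$ independent uniform colors. A sample is \emph{off} for $X\subseteq[K]$ if the fraction of its entries in $X$ differs from $|X|/K$ by more than $\tau$. This has probability at most $2e^{-2\tau^2Dt}$.

Let $Z_X$ be the total length of the samples that are off for $X$. Then
\[
\mathbb E\bigl[e^{\tau^2Z_X}\bigr]\le\prod_{x,t}\bigl(1+2e^{-\tau^2Dt}\bigr)\le e^{K/4},
\]
so $\Pr[Z_X>K/\tau^2]\le e^{-3K/4}<2^{-K}$. We may therefore fix the samples so that
\begin{equation}\label{eq:off}
Z_X\le25K/\delta^2\qquad\text{for all }X\subseteq[K].
\end{equation}

A vertex $u$ processes its outgoing edges one at a time. Let $Q$ be the union of its offers so far, and let the current edge $e$ have label $x$. The vertex rejects $S_{x,1},S_{x,2},\dots$ until it finds a sample that is not off for $A_e\setminus B_u$ and has at most a $2\tau$ fraction of its entries in $Q$. The offer $Q_e$ consists of the colors of this sample that lie in $A_e\setminus(B_u\cup Q)$.

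We show by induction that the search succeeds and that the accepted samples have total length at most $\tau K$. Suppose this holds before $e$, so that $|Q|\le\tau K$. Every sample rejected for $e$ or for an earlier edge is off for the current set $Q$ or for some $A\setminus B_u$ with $A\in\mathcal A$. By \eqref{eq:off}, the rejected samples have total length at most $50K/\delta^3<DK$. In particular, some sample is accepted for $e$.

Put $t_0=\lceil\delta^{-7}\rceil$. An edge that accepts an index $t>t_0$ has rejected total length $Dt(t-1)/2$, so its accepted length $Dt$ is at most $2/t_0$ times its rejected length. The total accepted length is thus at most
\[
\delta^{15}K\cdot Dt_0+\frac{100K}{t_0\delta^3}\le4\delta^3K+100\delta^4K\le\tau K .
\]

Finally, fix $v$ and $Y$, and let $e=(u\to v)$ satisfy $|A_e\setminus B_u|\ge|A_e\cap Y|+\delta K$. If the accepted sample is not off for $A_e\cap Y$, then at least a $\delta-4\tau>0$ fraction of its entries lie in $Q_e\setminus Y$. The edges entering $v$ have distinct labels and hence distinct samples. By \eqref{eq:off}, at most $|\mathcal A|\cdot25K/(\delta^2D)\le\delta K$ samples are off for some $A\cap Y$ with $A\in\mathcal A$.
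\end{proof}

\begin{lemma}[Completion]\label{lem:complete}
There is a constant $C_0$ with the following property. Let $0<\delta\le1/100$, $K\ge\delta^{-C_0}$ and $|\mathcal A|\le1/\delta$. Suppose that every edge $uv$ satisfies
\begin{equation}\label{eq:room}
\room(uv)\ge\deg_H(u)+\deg_H(v)+\delta K .
\end{equation}
In $\qp(1/\delta)+\cO(\log^*n)$ rounds, we can properly color all edges of $H$ with free colors, except for a subgraph of maximum degree at most $\delta K$.
\end{lemma}

\begin{proof}
Whenever we color an edge, we delete it from $H$ and block its color at both endpoints. This preserves \eqref{eq:room}, and the room of an edge never increases. Uncolored edges are \emph{active} or \emph{deferred}; initially all are active. By \eqref{eq:room} the maximum degree is at most $K$, and we begin by computing a labeling with $\Lambda K$ labels.

For a sufficiently large constant $C_1$, set
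\[
D=\lceil C_1\delta^{-18}\rceil,\qquad w=\lceil320D/\delta\rceil,\qquad m=\lceil K/w\rceil,\qquad L=\lceil\log(64/\delta)\rceil .
\]
Choose $C_0$ so that $K\ge w$. Split the palette into $m$ \emph{blocks} of at most $w$ colors.

\emph{Stages and batches.}
We run a stage for each $\ell=K/2,K/4,\dots$, ending with the first value below $\delta K$. At the start of stage $\ell$, every active edge has room at most $2\ell$. The stage will color or defer every active edge whose room stays at least $\ell$. By \eqref{eq:room}, no active edge survives the last stage. Note that $\ell\ge\delta K/2$ and $mw\le2K$, so
\begin{equation}\label{eq:scale}
\ell/m\ge\delta w/4\ge80D .
\end{equation}

By \eqref{eq:room}, the active graph has maximum degree at most $2\ell$. Starting from the initial labeling, we relabel it with at most $2\Lambda\ell$ labels in $\cO(\log^*(1/\delta))$ rounds. We split these labels into \emph{groups} of at most $g=\lfloor\ell/(320Lm)\rfloor\ge1$ labels, and the groups into $\cO(L)$ \emph{batches} of $m$ groups each, allowing empty groups. The batches are processed in order. The \emph{participants} of a batch are its active edges that have room at least $\ell$ when the batch begins.

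\emph{Deferring edges.}
Join the $m$ groups of the batch to the $m$ blocks by the $D$-regular expander of Theorem~\ref{ext:mss}. Each of the $D$ expander edges at a group is an \emph{option} of this group and points to a block. For $X\subseteq[K]$ and a group $J$, let $\cnt_J(X)$ be the number of colors of $X$ in the options of $J$, counted with multiplicity. The singular value bound gives
\[
\sum_J\Bigl(\frac{\cnt_J(X)}{Dw}-\frac{|X|}{mw}\Bigr)^2\le\frac{4m}D .
\]
A vertex $u$ \emph{distorts} $J$ if the term of $J$ exceeds $(\delta/20)^2$ for some set $X=A\cap B_u$ or $X=A\setminus B_u$ with $A\in\mathcal A$. A participant whose group is distorted by an endpoint is deferred and oriented away from one such endpoint.

A vertex distorts at most $3200m/(D\delta^3)$ groups, and has at most $g$ edges in each. Summing over all batches and stages, the deferred edges have out-degree $\cO(K/(D\delta^3))$. This is at most $(\delta/2)^{15}K$ if $C_1$ is large enough.

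\emph{Choosing blocks.}
Let $e=uv$ be a participant in group $J$ that was not deferred. By \eqref{eq:scale}, the number of free colors in its options is at least
\[
\cnt_J(A_e\setminus B_u)-\cnt_J(A_e\cap B_v)\ge\frac{D\ell}m-\frac{Dw\delta}{10}\ge\frac{D\ell}{2m}.
\]
Ignore options with fewer than $\ell/(4m)$ free colors, and round the other counts down to powers of two. These powers lie in $[\ell/(8m),w]$, so there are at most $L$ of them, and each is at least $10D$. Hence, for one such power $t$, the edge has $p$ options with at least $t$ free colors each, where $pt\ge D\ell/(8mL)$. Call $t$ the \emph{class} of $e$.

Give $e$ an auxiliary list consisting of the pairs $(o,i)$, where $o$ is one of these $p$ options and $1\le i\le\lfloor t/(10D)\rfloor$. The list has size at least $pt/(20D)\ge2g$. The edges of one group and one class form a graph of maximum degree at most $g$. We solve these list edge coloring instances in parallel by Theorem~\ref{ext:list}, and assign each edge to the block of its chosen option. Exactly $D$ options point to each block. So every vertex has at most $t/10$ edges of class $t$ assigned to any one block.

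\emph{Choosing colors.}
We handle all blocks in parallel and the classes in increasing order. An edge of class $t$ starts with at least $t$ free colors in its block. At most $0.4t$ adjacent edges of class at most $t$ are assigned to that block. Each class is therefore a $(\deg(e)+1)$-list edge coloring instance, and Theorem~\ref{ext:list} colors it.

Each of the instances above has at most $w$ colors and comes with a labeling that uses at most $Dg\le Dw$ labels. Since $Dw=\mathrm{poly}(1/\delta)$, it takes $\qp(1/\delta)$ rounds. In total we solve $\cO(L^3)$ instances in sequence.

\emph{The deferred edges.}
Apply Lemma~\ref{lem:offers} with parameter $\delta/2$ to the deferred edges. Every vertex $v$ initializes a set $Y_v$ with $B_v$ and its own offers. It then goes through its incoming edges. Whenever $Q_e\setminus Y_v$ is nonempty, it colors $e$ from this set and adds the color to $Y_v$. This coloring is proper.

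Here $B_v$ and $\deg_H(v)$ refer to the start of this step. At its end,
\[
|A_e\cap Y_v|\le|A_e\cap B_v|+\deg_H(v)+\delta K/2 .
\]
By \eqref{eq:room}, every edge $e=(u\to v)$ thus satisfies $|A_e\setminus B_u|\ge|A_e\cap Y_v|+\delta K/2$. An uncolored edge also satisfies $Q_e\subseteq Y_v$. So $v$ has at most $\delta K/2$ uncolored incoming edges, and it has at most $\delta K/2$ outgoing edges altogether.
\end{proof}

\section{Deterministic edge coloring algorithm}\label{sec:det}

\subsection{High level overview}

Fix the absolute constants
\[
c=\frac1{25\Lambda},\qquad\delta_1=\frac c{100},\qquad\theta=\delta_1^{15},\qquad j=\Bigl\lceil\log\frac{200}{c^2\theta}\Bigr\rceil .
\]
Let $k$ and $\rho$ be as in Corollary~\ref{cor:win}. For a sufficiently large absolute constant $q_0$, choose a prime $q$ with $q_0\rho^{j+1}\le q\le2q_0\rho^{j+1}$, and set
\[
h=\lfloor\Delta/q^2\rfloor,\qquad\delta=q^{-3},\qquad s=\lfloor ch/8\rfloor,\qquad K=2\Delta-s .
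\]
We have $q=\cO(\Delta^{\gamma(j+1)})$. Taking $\gamma$ small and then $\Delta$ large, we may assume that $h\ge\max\{\sqrt\Delta,\delta^{-C_0}\}$ and $h\ge0.9\Delta/q^2$, and that $h$ exceeds any constant we need.

Inside $[K]$, fix $q^2$ disjoint sets of $h$ colors, called \emph{cells}, and identify them with the points of $\mathbb F_q^2$. The algorithm has four phases.
\begin{enumerate}
\item Choose a subgraph $M$ and decide in which cell each of its edges will be colored.
\item Let certain vertices, the fillers, each choose a cell and win $h$ edges for it.
\item Color $M$, and let each filler use almost all of its cell.
\item Color the other edges, starting with those that have no slack of their own.
\end{enumerate}
Edges left uncolored by Lemma~\ref{lem:complete} are \emph{set aside} until the very end.

\subsection{Phase 1: Make cells busy}

Compute a labeling with $\Lambda\Delta$ labels, and split the labels into $\cO(1)$ intervals of length at most $c\Delta$. Start with an empty $M$ and process the intervals in order. For each interval, add all its edges whose endpoints both currently have $M$-degree less than $c\Delta$.

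Call a vertex \emph{rich} if its final $M$-degree is at least $c\Delta$. Then $M$ has maximum degree at most $2c\Delta$, and every edge of $G-M$ has a rich endpoint.

Relabel $M$ with at most $2c\Lambda\Delta=0.08\Delta$ labels, and distribute these labels evenly among the cells. The subgraph $M_a$ assigned to cell $a$ has maximum degree at most $h/10$. We use the following terms.
\begin{itemize}
\item A cell $a$ is \emph{busy} at $u$ if $\deg_{M_a}(u)\ge ch/2$.
\item A vertex is a \emph{filler} if at least $\Delta/3$ edges of $G-M$ join it to rich vertices.
\item A cell $a$ is \emph{promising} for $v$ if at least $c\Delta/2$ edges of $G-M$ join $v$ to vertices at which $a$ is busy.
\end{itemize}

\begin{lemma}\label{lem:fillers}
Every filler has at least $cq^2$ promising cells. Every other vertex is joined to fillers by at least $\Delta/2$ edges of $G-M$.
\end{lemma}

\begin{proof}
A rich vertex has at least $chq^2$ edges in $M$. At most half that many belong to cells that are not busy there. Hence it has at least $5cq^2$ busy cells.

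For a filler $v$, count the pairs consisting of an edge $uv$ of $G-M$ and a cell that is busy at $u$. There are at least $(5c/3)\Delta q^2$ such pairs. Cells that are not promising account for at most $c\Delta q^2/2$ of them, and each promising cell for at most $\Delta$. This proves the first claim.

A vertex that is not rich is a filler, since all its edges in $G-M$ lead to rich vertices. A vertex that is not a filler has at least $\Delta-2c\Delta-\Delta/3\ge\Delta/2$ edges of $G-M$ to vertices that are not rich.
\end{proof}

\subsection{Phase 2: Assign exclusive edges to each filler}

\begin{lemma}\label{lem:arcs}
In $\cO(k/\gamma+\log^*n)$ rounds, every filler $v$ can obtain a promising cell $a(v)$ and $h$ incoming arcs, which we say belong to $a(v)$. The arcs lie on distinct edges of $G-M$, and every vertex has at most $\theta h$ outgoing arcs belonging to any one cell.
\end{lemma}

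\begin{proof}
\emph{Curves.}
Weight each pair of distinct vertices by its number of common neighbors, and apply Theorem~\ref{ext:def} with defect $1/q$. Every vertex receives one of $\cO(q^2)\le q^3$ \emph{keys}. From any $v$, at most $\Delta^2/q$ paths of length two end at another vertex with the key of $v$.

Identify keys with distinct polynomials over $\mathbb F_q$ of degree at most $3$ and constant term zero. For such a polynomial $f$, the $q$ curves $\{(x,f(x)+y):x\in\mathbb F_q\}$ with $y\in\mathbb F_q$ partition the cells. By Lemma~\ref{lem:fillers}, each filler $v$ can choose a curve $\Gamma_v$ of its key that contains at least $cq$ promising cells. Curves of different keys share at most three cells.

Let $\dem(u,a)$ be the number of fillers $v'\in N(u)$ with $a\in\Gamma_{v'}$. For a filler $v$,
\[
\sum_{u\in N(v)}\sum_{a\in\Gamma_v}\dem(u,a)=\sum_{u\in N(v)}\ \sum_{\text{fillers }v'\in N(u)}|\Gamma_v\cap\Gamma_{v'}|\le3\Delta^2+q\cdot\frac{\Delta^2}q+q\Delta\le5\Delta^2 .
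\]
So at most $\Delta/4$ neighbors $u$ have $\sum_{a\in\Gamma_v}\dem(u,a)>20\Delta$. Create an arc $u\to v$ for every other neighbor with $uv\notin M$. This gives $v$ at least $\Delta/2$ arcs.

\emph{Choosing a cell.}
A cell $a\in\Gamma_v$ is \emph{admissible} for the arc $u\to v$ if it is promising for $v$ and $\dem(u,a)\le40\Delta/(cq)$. Each arc has at least $cq/2$ admissible cells. If $u$ spreads each outgoing arc uniformly over its admissible cells, every cell has load at most $80\Delta/(c^2q^2)$. By integrality of flows, $u$ can assign one admissible cell to each outgoing arc so that every cell receives at most $100h/c^2$ of them.

As $|\Gamma_v|=q$, some cell $a(v)$ is assigned to at least $d_0=\lceil\Delta/(2q)\rceil$ arcs entering $v$. The filler keeps exactly $d_0$ of these arcs and discards all others.

\emph{Contests.}
We now hold $j+1$ contests. In each, the arcs are partitioned into pairs and singletons. In the first contest, two arcs are paired if they lie on the same edge of $G$. In each later contest, every vertex pairs up its outgoing arcs within each cell, leaving at most one singleton per cell.

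View each pair as an edge between its two heads, which are distinct fillers at distance at most two in $G$. View each singleton as a half-edge. If every filler has $d_i$ arcs, this is a $d_i$-regular multigraph, and we orient it by Corollary~\ref{cor:win}. A filler may keep its arc in each pair or singleton that it wins. It keeps exactly $d_{i+1}=\lceil d_i/\rho\rceil$ such arcs.

All $d_i$ are at least $\Delta/(2q\rho^{j+1})\ge h\ge\sqrt\Delta$, so the corollary applies each time. After the first contest, the arcs lie on distinct edges. After the other $j$ contests, a vertex has at most $\lceil100h/(c^22^j)\rceil\le\theta h$ outgoing arcs per cell. Finally, each filler keeps $h$ of its arcs.
\end{proof}

\subsection{Phase 3: Fill the cells}

We treat all cells in parallel. For a cell $a$, the palette is $a$ itself, and the only region is $a$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:offers} to the arcs belonging to $a$, with parameter $\delta_1$ and no blocked colors. Each vertex offers at most $\delta_1h$ colors.
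\item Apply Lemma~\ref{lem:complete} to $M_a$ with parameter $\delta$, blocking at each vertex the colors it has offered. Condition \eqref{eq:room} holds because $h-2\delta_1h\ge h/5+\delta h$. At most $\delta h$ edges of $M_a$ are set aside at each vertex.
\item Each filler $v$ with $a(v)=a$ initializes $Y_v\subseteq a$ with its own offers and the colors of its edges in $M_a$. It goes through its incoming arcs. Whenever $Q_e\setminus Y_v$ is nonempty, it colors $e$ from this set and adds the color to $Y_v$.
\end{enumerate}
The result is a proper partial coloring. Uncolored arcs become ordinary edges again, and unused offers are released. From now on, $B_v$ is the set of colors on the edges at $v$. Call an uncolored edge $uv$ of $G-M$ \emph{good} if some cell $a$ satisfies
\begin{equation}\label{eq:good}
|B_u\cap a|+|B_v\cap a|\ge(1+c/4)h .
\end{equation}

\begin{lemma}\label{lem:good}
Every filler is incident to at least $c\Delta/4$ good edges. Every other vertex is joined to fillers by at least $\Delta/4$ uncolored edges of $G-M$.
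\end{lemma}

\begin{proof}
Let $v$ be a filler and $a=a(v)$. If $|Y_v|\le(1-\delta_1)h$ at the end of step 3, then Lemma~\ref{lem:offers} shows that all but $\delta_1h$ of its $h$ incoming arcs are colored. Otherwise $Y_v$ contains more than $(1-\delta_1)h$ colors, at most $\delta_1h$ of which are its own offers. In both cases $|B_v\cap a|\ge(1-2\delta_1)h$.

If $a$ is busy at $u$, then $|B_u\cap a|\ge(c/2-\delta)h$, so \eqref{eq:good} holds for $u$ and $v$. Since $a$ is promising, at least $c\Delta/2$ edges of $G-M$ join $v$ to such vertices. The only colored edges of $G-M$ are arcs, and every vertex is incident to at most $h+q^2\theta h\le c\Delta/4$ arcs. This proves the first claim. The second follows from the same bound and Lemma~\ref{lem:fillers}.
\end{proof}

\subsection{Phase 4: Complete the coloring}

Partition the uncolored edges of $G-M$ as follows. The set $E_3$ consists of the good edges, $E_2$ of the other edges incident to a filler, and $E_1$ of the rest. An edge of $E_1\cup E_2$ has region $[K]$. An edge of $E_3$ has region $[K]\setminus a$ for a cell $a$ satisfying \eqref{eq:good}. There are at most $q^2+1\le1/\delta$ regions. We apply Lemma~\ref{lem:complete} with palette $[K]$ and parameter $\delta$ to $E_1$, then $E_2$, then $E_3$.

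\begin{lemma}
Condition \eqref{eq:room} holds in all three applications.
\end{lemma}

\begin{proof}
Consider the start of the application to $E_i$. Let $\lambda(v)$ be the number of edges at $v$ in later sets, so that $|B_v|+\deg_{E_i}(v)+\lambda(v)\le\Delta$. For $uv\in E_i$, we get
\[
K-|B_u|-|B_v|\ge\deg_{E_i}(u)+\deg_{E_i}(v)+\lambda(u)+\lambda(v)-s .
\]
For $i\le2$, the left side is the room of $uv$, and Lemma~\ref{lem:good} gives $\lambda(u)+\lambda(v)\ge c\Delta/4\ge ch/4$. For $i=3$, the room exceeds the left side by $|B_u\cap a|+|B_v\cap a|-h$. This is at least $ch/4$, since \eqref{eq:good} persists as more edges are colored.

In each case the room exceeds $\deg_{E_i}(u)+\deg_{E_i}(v)$ by at least $ch/4-s\ge ch/8$. As $q$ is large, this is at least $2\Delta/q^3\ge\delta K$.
\end{proof}

The edges set aside in Phases 3 and 4 form a graph of maximum degree at most $q^2\delta h+3\delta K\le7\delta\Delta$. We color them by Lemma~\ref{lem:labels} with at most $7\Lambda\Delta/q^3\le s/2$ new colors.

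\subsection{Proofs of the deterministic results}

\begin{proof}[Proof of Theorem~\ref{thm:fewer}, deterministic part]
The algorithm uses at most $K+s/2=2\Delta-s/2$ colors, where
\[
s=\Omega(\Delta/q^2)=\Omega\bigl(\Delta/\min\{k^2,\Delta^\gamma\}^{2j+2}\bigr).
\]
Since $k\ge2$, we have $s/2\ge\Delta/k^C$ for an absolute constant $C$. If $\gamma<\varepsilon/(2j+2)$ and $\Delta$ is large, then also $s/2\ge\Delta^{1-\varepsilon}$.

The algorithm makes a constant number of sequential calls to Corollary~\ref{cor:win}, to Lemmas~\ref{lem:labels}, \ref{lem:offers} and \ref{lem:complete}, and to Theorem~\ref{ext:def}. All other steps take $\cO(1)$ rounds. Finally, $1/\delta=q^3\le k^{\cO(1)}$, so $\qp(1/\delta)=\cO(k)$. The total is $\cO(k+\log^*n)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
For $\Delta\ge\Delta_0(1/2)$, apply Theorem~\ref{thm:fewer} with $\varepsilon=1/2$. For smaller $\Delta$, apply Theorem~\ref{ext:const}.
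\end{proof}

\section{Randomized edge coloring algorithm}\label{sec:rand}

Only Corollary~\ref{cor:win} has to be replaced. We use the shattering approach that Ghaffari and Su \cite{GS} applied to sinkless orientation.

\begin{lemma}\label{lem:randwin}
With $k=\max\{2,\log_\Delta\log n\}$ and a suitable constant $c_1$, the conclusion of Corollary~\ref{cor:win} can be achieved with high probability by a randomized algorithm.
\end{lemma}

\begin{proof}
If $k^2>\Delta^\gamma$, split the vertices as before and use the randomized part of Theorem~\ref{ext:so}.

Otherwise, mark each edge independently with probability $1/2$, and orient the marked edges uniformly at random. A vertex is \emph{overloaded} if more than $3d/4$ of its edges are marked. Unmark all edges at overloaded vertices. Now every vertex has at least $\lceil d/4\rceil$ unmarked edges.

Call a vertex \emph{bad} if it has fewer than $d/8$ marked outgoing edges. This requires that it had fewer than $d/8$ before the unmarking, or that it or a neighbor was overloaded. By Chernoff bounds, the probability is $e^{-\Omega(d)}$. The event depends only on random choices within distance two. By Theorem~\ref{ext:shatter}, with high probability the bad vertices form components of size at most $N=d^{\cO(1)}\log n$.

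Each bad vertex picks $d'=\lceil d/4\rceil$ unmarked edges. An edge picked by only one endpoint becomes a half-edge. This gives a $d'$-regular multigraph with $\log_{d'}N=\cO(k)$. Since $k^{20}\le\Delta^{1/4}$ and $d'\ge\sqrt\Delta/4$, Theorem~\ref{thm:orient} applies. In $\cO(k)$ rounds it gives every bad vertex $\Omega(d/k^2)$ outgoing edges. All other vertices keep their marked outgoing edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand} and the randomized part of Theorem~\ref{thm:fewer}]
Run the algorithm of Section~\ref{sec:det} with the new value of $k$, using Lemma~\ref{lem:randwin} for the $j+1$ contests. The remaining steps are deterministic and take $\qp(k^{\cO(1)})+\cO(\log^*n)$ rounds. The number of colors is bounded as before. For bounded $\Delta$, Theorem~\ref{thm:rand} follows from Theorem~\ref{ext:const}.
\end{proof}

\appendix
\section{Complementary subroutines}\label{app}

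\begin{theorem}[Sinkless orientation; {\cite[Theorems 1.4 and 1.5]{HSO}} with rank two]\label{ext:so}
Let $d$ exceed a sufficiently large constant. A multigraph with at most $n$ vertices and minimum degree at least $d$, possibly with half-edges, can be oriented so that every vertex has an outgoing edge. This takes $\cO(1+\log_dn)$ deterministic rounds, or $\cO(1+\log_d\log n)$ randomized rounds with high probability.
\end{theorem}

\begin{theorem}[List edge coloring \cite{BKO}]\label{ext:list}
Suppose that a proper edge coloring with $X$ colors is given, and that each edge $uv$ has a list of at least $\deg(u)+\deg(v)-1$ colors from a common set of size $P$. A proper coloring from the lists can be found in $\qp(P)\cdot(1+\log^*X)$ deterministic rounds.
\end{theorem}

The main theorem of \cite{BKO} is phrased with identifiers. The form above follows from Lemmas 4.2 and 4.3 of that paper, which use only an initial edge coloring. Splitting the color space into about $\sqrt P$ parts, they give the recurrence $T(P)\le\mathrm{polylog}(P)\cdot(T(\cO(\sqrt P))+\log^*X)$, with $T(\cO(1))=\cO(1+\log^*X)$.

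\begin{theorem}[Weighted defective coloring \cite{Kuhn09,KS,FGGKR}]\label{ext:def}
Let $0<\eta<1$. In a graph with nonnegative edge weights, one can compute in $\cO(\log^*n)$ deterministic \LOCAL{} rounds a vertex coloring with $\cO(1/\eta^2)$ colors such that, at every vertex, the monochromatic edges carry at most an $\eta$ fraction of the incident weight.
\end{theorem}

\begin{theorem}[Expanders \cite{MSS}]\label{ext:mss}
For all $D\ge3$ and $m\ge1$, there is a $D$-regular bipartite multigraph with $m$ vertices on each side whose biadjacency matrix has all singular values other than the largest bounded by $2\sqrt{D-1}$.
\end{theorem}

\begin{theorem}[Shattering \cite{BEPS,FG}]\label{ext:shatter}
Consider a graph with at most $n$ vertices and maximum degree at most $d$, where $d\ge2$. Suppose that each vertex is bad with probability at most $d^{-C}$, as determined by independent random choices within distance two. If the constant $C$ is sufficiently large, then with high probability every component induced by the bad vertices has size $d^{\cO(1)}\log n$.
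\end{theorem}

\begin{theorem}[Bounded degree \cite{JMS}]\label{ext:const}
For every fixed $\Delta\ge3$, a $(2\Delta-2)$-edge coloring can be computed in $\cO(\log n)$ deterministic rounds, and with high probability in $\cO(\log\log n)$ randomized rounds.
\end{theorem}

\end{document}
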